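# Triangulation Complexity of Lens Spaces in Higher Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Lackenby and Purcell, the number of tetrahedra needed to triangulate a three-dimensional lens space is comparable to the sum of the digits of a continued fraction. In higher dimensions, Lim and Weinberger found the order of this number for the lens spaces $L(N;1,\dots,1)$.

We treat arbitrary lens spaces of dimension $2n-1$. For $n\ge3$ we prove that almost all lens spaces with fundamental group of order $N$ have triangulation complexity of exact order $(\log N)^{n-1}\log\log N$. For every lens space, and every odd-dimensional spherical space form, we determine the complexity up to a factor $O((\log N)^{(n-1)/2})$.

The sum of the digits is replaced by the volume of a union of boxes attached to the relative minima of a lattice. For the upper bound we realize the manifold as the boundary of the thin part of a nonpositively curved orbifold. The lower bounds come from Fourier analysis of $\rho$-invariants.

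## 1. Introduction

Let $n,N\ge2$ and let $q=(q_1,\dots,q_n)$ be a vector of units modulo $N$. Writing $e(x)=e^{2\pi ix}$, the group $\mathbb Z/N$ acts freely on the unit sphere of $\mathbb C^n$ by
$$g\cdot(z_1,\dots,z_n)=\big(e(gq_1/N)z_1,\dots,e(gq_n/N)z_n\big).$$
The quotient is the *lens space* $L(N;q)$.

The *triangulation complexity* $\Delta(M)$ of a closed smooth or PL manifold $M$ is the least number of top-dimensional simplices in a PL triangulation of $M$. Allowing simplices to be glued along their own faces, as is customary in dimension three, changes $\Delta$ by a bounded factor. Unless stated otherwise, the constants implied by $\ll$, $\asymp$ and $O(\cdot)$ depend only on $n$.

We first recall the case $n=2$. Matveev [Mat] and Jaco and Rubinstein [JR] conjectured an exact formula for the complexity of $L(N;1,q)$ in terms of the continued fraction $q/N=[0;a_1,\dots,a_s]$. Jaco, Rubinstein and Tillmann [JRT] confirmed it for infinite families. Cha [Cha] used $\rho$-invariants to show that $\Delta(L(N;1,1))\asymp N$. Lackenby and Purcell [LP] proved the conjecture up to a constant factor:
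$$\Delta(L(N;1,q))\asymp a_1+\dots+a_s .$$
For almost all $q$, this sum has order $\log N\log\log N$; see [ABH] and the references there.

The higher-dimensional analogue was taken up by Lim and Weinberger, who settled one family.

**Theorem 1.1** ([LW, Theorem 1.3]). *We have $\Delta(L(N;1,\dots,1))\asymp N^{n-1}$.*

This leaves open what replaces the continued fraction for general $q$, and how complex a typical lens space is. The join of $n$ polygons always gives $\Delta\ll N^{n-1}$, and we know of no earlier improvement of this bound for general $q$ when $n\geq3$. To state our answer we need the following notation.

**Definition 1.2.** For $g\in\mathbb Z/N$, let $v(g)\in(-\frac12,\frac12]^n$ be the vector congruent to $gq/N$ modulo $\mathbb Z^n$. For $g\ne0$, define the *box* and the *weight* of $g$ by
$$\Pi(g)=\prod_{i=1}^n\Big[0,\frac1{|v_i(g)|}\Big],\qquad w(g)=\frac{\operatorname{Leb}(\Pi(g))}N=\frac1{N\prod_i|v_i(g)|}.$$
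Put $w_{\max}=\max_{g\neq0}w(g)$. The *thin volume* of $L=L(N;q)$ is
$$V(L)=\frac1N\operatorname{Leb}\Big(\bigcup_{g\ne0}\Pi(g)\Big).$$

The maximal boxes correspond to relative minima of the lattice $\Lambda=\mathbb Z^n+\mathbb Z\,q/N$, that is, to its continued fraction in the sense of Minkowski and Voronoi. Large weights record excursions of the diagonal orbit of $\Lambda$ into the cusp of the space of lattices. For $L(N;1,q)$ the maximal boxes come from the convergents of $q/N$, and their weights are comparable to the digits. In that case $V(L)\asymp a_1+\dots+a_s$.

### 1.1. Main result

**Theorem 1.3.** *Every lens space $L=L(N;q)$ of dimension $2n-1$ satisfies*
$$w_{\max}+\frac{V(L)}{(\log N)^{(n-1)/2}}\ \ll\ \Delta(L)\ \ll\ V(L).$$

The inequality $w_{\max}\ll\Delta(L)$ can also be deduced from [LW, Theorem 1.1]. For $q=(1,\dots,1)$ we have $w_{\max}=V(L)=N^{n-1}$, which recovers Theorem 1.1.

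**Corollary 1.4.** *Every lens space satisfies $w_{\max}\ll\Delta(L)\ll(\log N)^{n-1}w_{\max}$ and $\Delta(L)\gg(\log N)^{(n-1)/2}$.*

Ratios of consecutive Fibonacci numbers give three-dimensional lens spaces of complexity $O(\log N)$. By the corollary, no such family exists in dimension seven or more.

### 1.2. Typical lens spaces

For almost all lens spaces the upper bound is sharp, and its order can be computed.

**Theorem 1.5.** *Let $n\ge3$. There are constants $c,C>0$, depending only on $n$, such that the proportion of $q\in((\mathbb Z/N)^\times)^n$ satisfying*
$$c\,(\log N)^{n-1}\log\log N\ \le\ \Delta(L(N;q))\ \le\ C\,(\log N)^{n-1}\log\log N$$
*tends to $1$ as $N\to\infty$ through all integers.*

### 1.3. Spherical space forms

Let $\Gamma\subset\mathrm O(2n)$ be a finite group acting freely on $S^{2n-1}$. By Jordan's theorem, $\Gamma$ has an abelian normal subgroup $G$ whose index is bounded in terms of $n$. This subgroup is cyclic, because it acts freely. Hence $S^{2n-1}/G$ is a lens space.

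**Theorem 1.6.** *Let $M=S^{2n-1}/\Gamma$ and $L=S^{2n-1}/G$ be as above, with $N=|G|\ge3$. Then*
$$\frac{V(L)}{(\log N)^{(n-1)/2}}\ \ll\ \Delta(M)\ \ll\ V(L).$$

The condition $N\ge3$ excludes finitely many manifolds in each dimension.

**Remark 1.7.** Our upper bounds come from Riemannian metrics. The three theorems therefore remain true if $\Delta$ is replaced by the infimal volume of a metric with $|\sec|\le1$ and injectivity radius at least $1$.

### 1.4. Further discussion and open questions

For an individual lens space, the two sides of Theorem 1.3 may differ by a power of $\log N$. We do not know whether $\Delta(L)\asymp V(L)$ holds for *every* lens space when $n\ge3$.

Our lower bounds use two ideas from discrepancy theory: Roth's orthogonality argument [Ro], which accounts for the exponent $(n-1)/2$, and Riesz products as used by Halász [Ha]. Sums over relative minima appear in Bykovskii's bound for the discrepancy of Korobov point sets [By]. Illarionov [Il] proved almost sure estimates for that discrepancy, with the same logarithms in the upper bound as in Theorem 1.5. Those results depend on the short vectors of the dual of $\Lambda$, so we prove the counting estimates for $\Lambda$ directly.

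### 1.5. Organization of the paper

Section 2 bounds $\rho$-invariants by the number of simplices. Section 3 constructs the metric behind the upper bounds. Section 4 proves the theorems, assuming two counting propositions. Section 5 explains the strategy for these propositions, Section 6 collects auxiliary results, and Section 7 proves them.

## 2. Rho-invariants: abstract theory

A class $\chi\in H^1(W;\mathbb Z/N)$ defines a flat unitary line bundle $\mathbb C_\chi$ on $W$. For a compact oriented PL manifold $W$ of dimension $2n$, let $\operatorname{sign}(W;\chi)$ be the signature of the intersection form on $H_n(W;\mathbb C_\chi)$. When $n$ is odd, the form is first multiplied by $i$ to make it Hermitian. We use the following classical facts.

**Theorem 2.1** ([APS, §2]; see [Wa, §§14B–14C] for the PL case). *Closed oriented PL manifolds $M$ of dimension $2n-1$ with a class $\chi\in H^1(M;\mathbb Z/N)$ have a real invariant $\rho(M,\chi)$. It is additive under disjoint union, changes sign with the orientation, and satisfies*
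$$\rho(\partial W,\chi|_{\partial W})=\operatorname{sign}(W;0)-\operatorname{sign}(W;\chi).$$
*For the class $\chi_t\in H^1(L(N;q);\mathbb Z/N)$ corresponding to $t\in\mathbb Z/N$,*
$$\rho(L(N;q),\chi_t)=\frac{c_n}N\sum_{g\ne0}\big(e(tg/N)-1\big)\prod_{i=1}^n\cot\frac{\pi gq_i}N,\qquad |c_n|=1.$$

Theorem 1.1 of [LW] bounds each Fourier coefficient of $t\mapsto\rho(L,\chi_t)$ by $O(\Delta(L))$. We need the same bound for the function itself. As in [Cha, LW, CL], it comes from a bordism of linear size. We include a direct proof based on the reflection construction of Davis [Da].

**Proposition 2.2.** *Let $M$ be a closed oriented PL manifold of dimension $2n-1$, and let $\bar\rho$ be the mean of $\rho(M,\cdot)$ over $H^1(M;\mathbb Z/N)$. Then $|\rho(M,\chi)-\bar\rho|\ll\Delta(M)$ for every $\chi$.*

*Proof.* Let $K$ be a minimal triangulation, with first and second barycentric subdivisions $K'$ and $K''$. For $0\le i\le2n-1$, let $X_i$ be the union of the closed stars in $K''$ of the barycentres of the $i$-simplices of $K$. These stars are the top-dimensional dual cells of $K'$. The sets $X_i$ cover $M$, and each is a disjoint union of balls. Define
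$$W=\big(M\times[0,1]\times\{0,1\}^{2n}\big)/\sim,$$
where $(x,1,\varepsilon)\sim(x,1,\varepsilon')$ if $x\in X_i$ for every $i$ with $\varepsilon_i\ne\varepsilon_i'$.

An interior point $x$ of the cell dual to a $k$-simplex of $K'$ lies in exactly $k+1$ of the sets $X_i$. Near $(x,1)$, the manifold $M\times[0,1]$ is PL homeomorphic to $\mathbb R^{2n-1-k}\times[0,\infty)^{k+1}$, with the sets $X_i\times\{1\}$ as facets. The $2^{k+1}$ copies meeting there fit together to form $\mathbb R^{2n}$.

So $W$ is a compact PL manifold. Orient the copy indexed by $\varepsilon$ with the sign $(-1)^{|\varepsilon|}$. Up to an overall sign, $\partial W$ is then the disjoint union of the manifolds $(-1)^{|\varepsilon|}M$. Since $W$ has a cell structure with $O(\Delta(M))$ cells, all its twisted signatures are $O(\Delta(M))$.

Let $\pi\colon W\to M$ be the projection, and let $\varphi_0,\dots,\varphi_{2n-1}\in H^1(M;\mathbb Z/N)$. Let $W_i^0$ and $W_i^1$ be the unions of the copies with $\varepsilon_i=0$ and $\varepsilon_i=1$. Then $\pi(W_i^0\cap W_i^1)\subset X_i$. As $H^1(X_i)=0$, the class $\varphi_i$ lifts to $H^1(M,X_i)$. Let $\tilde\varphi_i$ be the image of a lift under
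$$H^1(M,X_i)\xrightarrow{\ \pi^*\ }H^1(W_i^1,W_i^0\cap W_i^1)\cong H^1(W,W_i^0)\longrightarrow H^1(W).$$
It restricts to $\varepsilon_i\varphi_i$ on the boundary copy indexed by $\varepsilon$. Applying Theorem 2.1 to $\pi^*\chi+\sum_i\tilde\varphi_i$ gives
$$\Big|\sum_{\varepsilon}(-1)^{|\varepsilon|}\rho\Big(M,\chi+\sum_i\varepsilon_i\varphi_i\Big)\Big|\ll\Delta(M).$$

Now average over all choices of the $\varphi_i$. For $\varepsilon\ne0$, the class $\chi+\sum_i\varepsilon_i\varphi_i$ is uniformly distributed. The signs of these terms add up to $-1$, so the average of the sum is $\rho(M,\chi)-\bar\rho$. ∎

Call $g\in\mathbb Z/N$ *small* if $g\ne0$ and $|v_i(g)|\le\frac14$ for all $i$.

**Corollary 2.3.** *For every lens space $L$ there is a real function $F(t)=\sum_{g\ne0}\hat F(g)e(tg/N)$ on $\mathbb Z/N$ with $\max|F|\ll\Delta(L)$, such that*
$$|\hat F(g)|\le\pi^{-n}w(g)\ \text{ for all }g\neq0,\qquad|\hat F(g)|\ge4^{-n}w(g)\ \text{ for small }g.$$

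*Proof.* Take $F(t)=\rho(L,\chi_t)-\bar\rho$. Then use $\cot\pi x\le1/(\pi x)$ on $(0,\frac12]$ and $\cot\pi x\ge1/(4x)$ on $(0,\frac14]$. ∎

## 3. A metric of bounded geometry

The aim of this section is to prove the following.

**Proposition 3.1.** *Let $M=S^{2n-1}/\Gamma$ and $L=S^{2n-1}/G$ be as in Theorem 1.6. Then $M$ has a Riemannian metric with $|\sec|\le1$, injectivity radius at least $1$, and volume $O(V(L))$.*

### 3.1. The ambient space

Choose coordinates in which $G=\mathbb Z/N$ acts as in the introduction. After conjugating some coordinates, we may assume that $q_i\equiv\pm q_j$ implies $q_i\equiv q_j$. Grouping equal entries gives the decomposition $\mathbb C^n=\bigoplus_kE_k$ into real isotypic components. Here $E_k$ has complex dimension $d_k$, and $g$ acts on it by a scalar $e(gq^{(k)}/N)$.

Since $N\ge3$, the complex structure of $E_k$ is a real multiple of the skew-symmetric part of any generator of $G$. As $\Gamma$ normalizes $G$, it permutes the spaces $E_k$ by unitary or antiunitary maps.

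Write points of $E_k$ as $z_k=\sinh(r)\,\xi$ with $|\xi|=1$. Write the round metric on the unit sphere as $\alpha^2+\sigma$, where $\alpha$ is the one-form dual to the Hopf direction. Give $E_k$ the metric
$$dr^2+\sinh^2(r)\,\alpha^2+4\sinh^2(r/2)\,\sigma .$$
This is complex hyperbolic space, with curvature in $[-1,-\frac14]$. Complex lines through $0$ are totally geodesic planes of curvature $-1$. The spheres about $0$ have principal curvatures $\coth r$ and $\frac12\coth(r/2)\le\coth r$.

Let $X$ be $\mathbb C^n$ with the product metric. It is a Hadamard manifold with $|\sec|\le1$, and $\Gamma$ acts on it by isometries. For points $z$, the symbol $|z|$ still denotes the Euclidean norm. Gradients, Hessians, their norms, and $\operatorname{dist}$ refer to $X$.

The function $s_k=|z_k|^2=\sinh^2r_k$ satisfies
$$|\nabla s_k|\le2(1+s_k),\qquad|\operatorname{Hess}s_k|\le4(1+s_k).\tag{3.1}$$
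The Euler vector field of $\mathbb C^n$ is $Y=\sum_k\tanh(r_k)\,\partial_{r_k}$. The Laplacian of $r_k$ is at most $(2d_k-1)\coth r_k$, so
$$|Y|\le\sqrt n,\qquad\operatorname{div}Y\le2n.\tag{3.2}$$

### 3.2. Proof of Proposition 3.1

For $z\ne0$ define
$$\delta_g(z)=|gz-z|^2=\sum_k4\sin^2\Big(\frac{\pi gq^{(k)}}N\Big)s_k,\qquad\Phi(z)=\sum_{g\ne0}\delta_g(z)^{-n-1}.$$
The function $\Phi$ is smooth, positive, $\Gamma$-invariant, and homogeneous of degree $-2n-2$. Put $\Sigma=\{\Phi=1\}$ and $\Omega=\{\Phi\ge1\}\cup\{0\}$. Radial projection is a diffeomorphism from $\Sigma/\Gamma$ to $M$. We show that a bounded rescaling of the metric induced from $X$ has the required properties.

**Step 1: Curvature.** On $\Sigma$ we have $\delta_g\ge1$ for all $g\ne0$. By (3.1), both $|\nabla\delta_g|$ and $|\operatorname{Hess}\delta_g|$ are $O(\delta_g)$ there. Summing over $g$ gives
$$|\nabla\Phi|+|\operatorname{Hess}\Phi|\ll\sum_{g\neq0}\delta_g^{-n-1}=1\quad\text{on }\Sigma.$$
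Homogeneity gives $Y\Phi=-2n-2$ on $\Sigma$, so $|\nabla\Phi|\gg1$ by (3.2). The second fundamental form of $\Sigma$ is therefore bounded by a constant $\kappa=\kappa(n)$. By the Gauss equation, $|\sec_\Sigma|\ll1$.

**Step 2: Injectivity radius.** Let $z\in\Sigma$ and $g\in G\setminus\{0\}$. For some $k$ we have $|gz_k-z_k|\ge n^{-1/2}$. In the hyperbolic plane $\mathbb Cz_k$,
$$2\sinh\big(\operatorname{dist}(z_k,gz_k)/2\big)=|gz_k-z_k|.$$
Hence $\operatorname{dist}(z,gz)\gg1$. Since $g$ fixes the origin, also $\operatorname{dist}(z,0)\gg1$.

Now let $\gamma\in\Gamma$ be nontrivial, and choose $1\le m\le[\Gamma:G]$ with $\gamma^m\in G$. If $\gamma^m$ is nontrivial, then $m\operatorname{dist}(z,\gamma z)\ge\operatorname{dist}(z,\gamma^mz)\gg1$. Otherwise, the circumcentre of the $\gamma$-orbit of $z$ lies within distance $m\operatorname{dist}(z,\gamma z)$ of $z$. It is fixed by $\gamma$, so it is the origin. In both cases $\operatorname{dist}(z,\gamma z)\gg1$.

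Next let $c$ be a unit speed closed geodesic of $\Sigma$, of length $\lambda$. Its curvature in $X$ is at most $\kappa$. The Hessian of half the squared distance from a point of $X$ is at least the metric. Thus $f(t)=\frac12\operatorname{dist}(c(t),c(0))^2$ satisfies $f''\ge1-\kappa\lambda/2$. Since $f$ has a maximum, $\lambda\ge2/\kappa$.

Every closed geodesic of $\Sigma/\Gamma$ therefore has length $\gg1$. By Step 1 and Klingenberg's lemma, the injectivity radius of $\Sigma/\Gamma$ is $\gg1$.

**Step 3: Volume.** The outer unit normal $\nu$ of $\Sigma$ satisfies $\langle Y,\nu\rangle=(2n+2)/|\nabla\Phi|\gg1$. The divergence theorem and (3.2) give $\operatorname{vol}(\Sigma)\ll\operatorname{vol}(\Omega)$.

Let $z\in\Omega\setminus\{0\}$ and $d=\min_{g\ne0}|gz-z|$. The orbit $Gz$ is $d$-separated in Euclidean $\mathbb R^{2n}$, so a packing argument gives $1\le\Phi(z)\ll d^{-2n-2}$. Thus $d\ll1$. In other words, there is $g\ne0$ such that
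$$|z_k|\le\frac C{\|gq^{(k)}/N\|}\quad\text{for all }k,\tag{3.3}$$
where $C=C(n)$ and $\|\cdot\|$ is the distance to the nearest integer.

In terms of $u=|z_k|=\sinh r$, the radial volume element of $E_k$ satisfies
$$\sinh r\,\big(2\sinh(r/2)\big)^{2d_k-2}\,dr\le(2u)^{d_k-1}\,du.$$
Send $y\in[0,\infty)^n$ to $(u_k)_k$, where $u_k$ is the largest coordinate of $y$ in the $k$-th block. This map carries Lebesgue measure to $\prod_kd_ku_k^{d_k-1}du_k$. The preimage of the region (3.3) is the dilated box $C\,\Pi(g)$. Hence
$$\operatorname{vol}(\Omega)\ll\operatorname{Leb}\Big(\bigcup_{g\neq0}\Pi(g)\Big)=N\,V(L).$$
Dividing by $|\Gamma|\ge N$ gives $\operatorname{vol}(\Sigma/\Gamma)\ll V(L)$. ∎

## 4. Proofs of Theorems 1.3, 1.5 and 1.6 assuming Propositions 4.4 and 4.5

From now on we write $\ell=\log N$. Only Theorem 1.5 depends on the two propositions.

### 4.1. Proofs of Theorems 1.3 and 1.6

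We will need the following two results.

**Theorem 4.1** ([CMS]; see also [Bo]). *A closed Riemannian manifold $M$ with $|\sec|\le1$ and injectivity radius at least $1$ has a smooth triangulation with at most $C\operatorname{vol}(M)$ simplices, where $C$ depends only on $\dim M$.*

**Lemma 4.2.** *Every set $A$ of nonzero elements of $\mathbb Z/N$ has a subset $S$ with $|S|\ll\ell^{n-1}$ and $\bigcup_{g\in A}\Pi(g)\subset\bigcup_{g\in S}2\Pi(g)$.*

*Proof.* Sort the elements of $A$ by the dyadic intervals containing $|v_1(g)|,\dots,|v_{n-1}(g)|\in[1/N,1/2]$. From each class choose an element with least $|v_n(g)|$. ∎

*Proof of Theorem 1.3.* We may assume $N\ge3$. The upper bound follows from Theorem 4.1 and Proposition 3.1 with $\Gamma=G$.

For the lower bound, let $g\ne0$. By the pigeonhole principle there is $1\le k\le4^n$ with $\|kv_i(g)\|\le\frac14$ for all $i$. If $kg\ne0$, then $kg$ is small and $\Pi(g)\subset4^n\Pi(kg)$. If $kg=0$, then $\Pi(g)\subset[0,4^n]^n$. So Corollary 2.3 gives
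$$w_{\max}\ll1+\max_{g\text{ small}}w(g)\ll\Delta(L).$$
Apply Lemma 4.2 to the set of small elements. By the Cauchy–Schwarz inequality and Parseval's identity,
$$V(L)\ll1+\sum_{g\in S}w(g)\ll1+|S|^{1/2}\Big(\sum_{g\neq0}|\hat F(g)|^2\Big)^{1/2}\ll\ell^{(n-1)/2}\Delta(L).\qquad∎$$

*Proof of Corollary 1.4.* Lemma 4.2 gives $V(L)\ll\ell^{n-1}w_{\max}$, which proves the first claim.

Suppose that $y\in[1,\infty)^n$ and $\prod_iy_i<2^{-n}N$. Divide the torus $\mathbb R^n/\mathbb Z^n$ into $\prod_i\lceil y_i\rceil<N$ boxes with sides $1/\lceil y_i\rceil$. Two of the $N$ points $gq/N$ lie in the same box, so $y\in\Pi(g)$ for some $g\ne0$. For large $N$, the set of such $y$ has measure $\gg N\ell^{n-1}$. Hence $V(L)\gg\ell^{n-1}$, and the second claim follows. ∎

*Proof of Theorem 1.6.* The upper bound follows from Proposition 3.1 and Theorem 4.1. Lifting a triangulation gives $\Delta(L)\le[\Gamma:G]\,\Delta(M)$, so the lower bound follows from Theorem 1.3. ∎

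### 4.2. Proof of Theorem 1.5

Call a set $U$ of nonzero elements *$D$-separated* if, for all distinct $g,g'\in U$ and every $i$, the ratio $|v_i(g)|/|v_i(g')|$ lies outside $(1/D,D)$. On such a set the Cauchy–Schwarz step can be avoided.

**Lemma 4.3.** *Let $U$ be a $D$-separated set of small elements with weights in $[1,H]$, where $D>\max(3,H)$. Then*
$$\max|F|\ge4^{-n}\sum_{g\in U}w(g)-\frac{2^{|U|}H}D .$$

*Proof.* For $g\in U$ choose $c_g$ with $|c_g|=1$ and $c_g\hat F(-g)=|\hat F(g)|$. Consider the nonnegative function
$$\Psi(t)=\prod_{g\in U}\big(1+\operatorname{Re}(c_ge(tg/N))\big)=\sum_{\varepsilon\in\{0,\pm1\}^U}2^{-|\varepsilon|}\Big(\prod_gc_g^{\varepsilon_g}\Big)e(tg_\varepsilon/N).$$
Here $g_\varepsilon=\sum_g\varepsilon_gg$, and $|\varepsilon|$ is the number of nonzero entries of $\varepsilon$.

Let $|\varepsilon|\ge2$. Put $z=\sum_g\varepsilon_gv(g)$ and $m_i=\max_{\varepsilon_g\ne0}|v_i(g)|$. By separation,
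$$m_i/2\le|z_i|\le3m_i/2<1/2.$$
So $z=v(g_\varepsilon)$ and $g_\varepsilon\ne0$. In particular, $\Psi$ has mean $1$.

Choose distinct $g,g'$ in the support of $\varepsilon$. For some $i$ we have $|v_i(g')|\ge D|v_i(g)|$, since otherwise $w(g')\ge D^nw(g)>H$. Hence $w(g_\varepsilon)\le2^nH/D$, and so $|\hat F(g_\varepsilon)|\le H/D$.

In the mean of $F\Psi$, the term $\varepsilon=0$ contributes nothing. The terms with $|\varepsilon|=1$ contribute $\sum_{g\in U}|\hat F(g)|$, because $F$ is real. The others contribute at most $2^{|U|}H/D$ in absolute value, since $\sum_\varepsilon2^{-|\varepsilon|}=2^{|U|}$. Finally, the mean of $F\Psi$ is at most $\max|F|$. ∎

For the rest of the paper, $n\ge3$ and $N$ is large. Let $\mathbb P^*$ be the uniform probability measure on $q\in((\mathbb Z/N)^\times)^n$.

**Proposition 4.4.** *With $\mathbb P^*$-probability $1-o(1)$, we have $w_{\max}\le\ell^{n-1}\log\ell$ and $V(L)\ll\ell^{n-1}\log\ell$.*

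**Proposition 4.5.** *With $\mathbb P^*$-probability $1-o(1)$, there is a $2^{\sqrt\ell/2}$-separated set $U$ of small elements, with weights in $[1,\ell^n]$, such that*
$$|U|\ll\ell^{1/10}\qquad\text{and}\qquad\sum_{g\in U}w(g)\gg\ell^{n-1}\log\ell.$$

*Proof of Theorem 1.5.* The upper bound follows from Theorem 1.3 and Proposition 4.4. For the lower bound, apply Lemma 4.3 to the set in Proposition 4.5. The error term $2^{|U|}\ell^n2^{-\sqrt\ell/2}$ tends to zero, so Corollary 2.3 gives $\Delta(L)\gg\ell^{n-1}\log\ell$. ∎

## 5. Strategy for the counting estimates

### 5.1. Notation and setup

Let $\mathbb P$ be the uniform measure on all $q\in(\mathbb Z/N)^n$, with $v(g)$ defined as before. Write $\mathbb E$ and $\mathbb E^*$ for the two expectations. Since $N/\varphi(N)\ll\log\ell$, every $Z\ge0$ satisfies
$$\mathbb E^*Z\ll(\log\ell)^n\,\mathbb EZ.\tag{5.1}$$

Put
$$B=e^{\sqrt\ell},\qquad G'=\{g\in\mathbb Z/N:\gcd(g,N)\le B\}.$$
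The mean of $\log\gcd(g,N)$ over $\mathbb Z/N$ is at most $\sum_{p\mid N}(\log p)/(p-1)\ll\log\ell$. By Markov's inequality,
$$N-|G'|\ll N\ell^{-1/3}.\tag{5.2}$$

For $j\in\mathbb Z_{\geq1}^n$, put $\eta_i=2^{-j_i}$ and define the *cell*
$$C_j=\{y:\eta_i\le\|y_i\|<2\eta_i\text{ for all }i\}.$$
Its *level* is $T=1/(N\prod_i\eta_i)$. The levels form a geometric progression with ratio $2$. If $v(g)\in C_j$, then $2^{-n}T<w(g)\le T$.

A subgroup of $\mathbb R/\mathbb Z$ of order $m$ has at most $4m\eta$ elements with $0<\|y\|<2\eta$. Thus, for every $g$,
$$\mathbb P(v(g)\in C_j)\ll\frac1{NT}.\tag{5.3}$$

A cell is *regular* if $1\le T\le\ell^n$ and $\eta_i\le1/B$ for all $i$. Since $n\geq3$, a regular cell satisfies
$$B^2\ell^{-n}\le N\eta_i\le N/B.\tag{5.4}$$
Each level $T\in[1,\ell^n]$ has $O(\ell^{n-1})$ cells, of which $O(\ell^{n-3/2})$ are not regular.

### 5.2. Outline

We expect about $\ell^{n-1}/T$ elements at level $T$. Each level up to $\ell^{n-1}$ should then carry total weight about $\ell^{n-1}$, and there are about $\log\ell$ such levels. The proof has three steps.

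**Step 1: The highest levels** (Lemma 6.1). Here we cannot afford the loss in (5.1), so we estimate the first moment directly under $\mathbb P^*$.

**Step 2: Pair correlations** (Lemmas 6.2 and 6.3). The vectors $v(g)$ and $v(g')$ are nearly independent unless $ag+bg'=0$ for small integers $a,b$. This shows that the count at each lower level is concentrated.

**Step 3: Separation** (Section 7.2). For short vectors, such a relation forces $v(g)$ and $v(g')$ to be collinear. With high probability, all other pairs of large weight in a suitable region are far apart in every coordinate. We then keep one vector from each line.

## 6. Auxiliary results

### 6.1. A first moment bound

**Lemma 6.1.** *For $T\ge1$, we have $\mathbb E^*\#\{g\ne0:w(g)\ge T\}\ll\ell^{n-1}/T+N^{-1/2}$.*

*Proof.* Let $g$ have order $m\ge2$. Under $\mathbb P^*$, the numbers $y_i=|v_i(g)|$ are independent. Each is distributed as $\|a/m\|$ for a uniform unit $a$ modulo $m$. By Mertens' theorem,
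$$\mathbb E^*\frac1{y_i}\le\frac{2m}{\varphi(m)}\sum_{\substack{a\le m\\(a,m)=1}}\frac1a\le2\prod_{p\le m}\Big(1-\frac1p\Big)^{-1}\ll\ell.$$
Put $t_m=\tau(m)/\varphi(m)$, where $\tau$ is the divisor function. By inclusion–exclusion, $\mathbb P^*(y_i\le t)\le2t+2t_m$.

The event $w(g)\ge T$ says that $\prod_iy_i\le1/(NT)$. Suppose it holds with some $y_i>t_m$, say $y_n>t_m$. Then
$$t_m<y_n\le t:=\frac1{NTy_1\cdots y_{n-1}}.$$
Given the other coordinates, this has probability at most $4t$. So this case has probability $O(\ell^{n-1}/(NT))$, and summing over $g$ gives the first term.

The remaining case has probability at most $(4t_m)^n$. It can occur only if $m^n\ge N$, because $y_i\ge1/m$. Its total contribution is at most
$$\sum_{m\mid N,\ m\ge N^{1/n}}\varphi(m)(4t_m)^n\le N^{-(n-1)/n+o(1)}\ll N^{-1/2}.\qquad∎$$

### 6.2. Pair correlations

For $g,g'\in G'$ define
$$\Lambda_{g,g'}=\{(a,b)\in\mathbb Z^2:ag+bg'=0\},\qquad h(g,g')=\min\{|ab|:(a,b)\in\Lambda_{g,g'},\ ab\ne0\}.$$
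The index of $\Lambda_{g,g'}$ in $\mathbb Z^2$ lies in $[N/B,N]$. Its nonzero vectors on the axes have length at least $N/B>\sqrt N$. By Minkowski's theorem, $h\le N$.

A given $(a,b)$ belongs to $\Lambda_{g,g'}$ for at most $N\gcd(a,b)$ pairs. Hence $O(NR\log^2(2R))$ pairs have $h\le R$. Summing over dyadic ranges gives, for $R\geq 1$,
$$\sum_{g,g'\in G'}h^{-1/2}\ll N^{3/2}\ell^2,\qquad\sum_{g,g'\in G'}h^{-1}\ll N\ell^3,\qquad\sum_{\substack{g,g'\in G'\\h\ge R}}h^{-3/2}\ll NR^{-1/3}.\tag{6.1}$$

Let $I_\eta$ be the indicator function of $\{y\in\mathbb R/\mathbb Z:\eta\le\|y\|<2\eta\}$, and put $f_\eta=I_\eta-2\eta$.

**Lemma 6.2.** *Let $g,g'\in G'$, and let $\eta,\eta'$ satisfy (5.4). Put*
$$\mu=\min\{\max(|a|\eta,|b|\eta'):(a,b)\in\Lambda_{g,g'}\setminus\{0\}\}.$$
*This minimum is attained with $ab\ne0$, so that $\mu\ge(h\eta\eta')^{1/2}$. For $x$ uniform in $\mathbb Z/N$,*
$$\mathbb E\,I_\eta\Big(\frac{gx}N\Big)I_{\eta'}\Big(\frac{g'x}N\Big)=4\eta\eta'+O\Big(\frac{\eta\eta'}\mu\Big),\qquad\Big|\mathbb E\,f_\eta\Big(\frac{gx}N\Big)f_{\eta'}\Big(\frac{g'x}N\Big)\Big|\ll\frac{\eta\eta'}\mu.$$

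*Proof.* Minkowski's theorem gives $\mu\le(N\eta\eta')^{1/2}$. A nonzero lattice vector $(a,0)$ has $|a|\eta\ge N\eta/B$. This exceeds $(N\eta\eta')^{1/2}$, since $N\eta/\eta'\ge B^3\ell^{-n}>B^2$. The other axis is treated in the same way.

The point $(gx/N,g'x/N)$ is uniform on $\Lambda_{g,g'}^*/\mathbb Z^2$, where the star denotes the dual lattice. Rescale the axes by $1/\eta$ and $1/\eta'$. Let $c$ be the covolume of the rescaled dual lattice, and let $\lambda_1\le\lambda_2$ be its successive minima. Then $\lambda_1\lambda_2\asymp c$ and $\lambda_2\asymp1/\mu$. The first expectation equals $c\,\eta\eta'P$, where $P$ is the number of lattice points in the four unit squares $\{1\le|y_1|,|y_2|<2\}$.

We claim that $P=4/c+O(\lambda_2/c)$. If $\lambda_2\le1$, this follows by tiling the plane with fundamental parallelograms of diameter $O(\lambda_2)$. If $\lambda_2>1$, the main term is absorbed by the error. In that case either $P=0$, or $\lambda_1\ll1$ and $P\ll1/\lambda_1\asymp\lambda_2/c$. This proves the first estimate.

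If $g$ has order $m$, then $\mathbb EI_\eta(gx/N)=2\eta+O(1/m)$. Since $(m,0)\in\Lambda_{g,g'}$, we have $1/m\le\eta/\mu$. The same argument applies to $g'$. Expanding $f_\eta f_{\eta'}$ gives the second estimate. ∎

### 6.3. Concentration

**Lemma 6.3.** *Let $J$ be a set of regular cells of the same level $T$. Let $X_J$ be the number of $g\in G'$ such that $v(g)$ lies in one of them. Then*
$$\mathbb E\Big|X_J-\frac{2^n|J|}T\Big|\ll\ell^{-1/3}\frac{|J|}T+\Big(\frac{|J|}T\Big)^{1/2}.$$

*Proof.* Expanding $\prod_i(2\eta_i+f_{\eta_i})$ gives $X_J=\sum_{j\in J}\sum_{A\subset\{1,\dots,n\}}Y_{j,A}$, where
$$Y_{j,A}=\prod_{i\notin A}2\eta_i\cdot\sum_{g\in G'}\prod_{i\in A}f_{\eta_i}\Big(\frac{gq_i}N\Big).$$

**Case 1: $A=\emptyset$.** By (5.2), $Y_{j,A}=2^nT^{-1}(1+O(\ell^{-1/3}))$.

**Case 2: $|A|=1$.** Let $A=\{i\}$ and $\eta=\eta_i$. The complete sum $\sum_{g\in\mathbb Z/N}f_\eta(gx/N)$ is $O(B)$ for $x\in G'$, and is $O(N\eta)$ for every $x$. Moreover, $\mathbb E|f_\eta(gx/N)|\ll\eta$ for every $g$. By (5.2) and (5.4),
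$$\mathbb E\Big|\sum_{g\in G'}f_\eta\Big(\frac{gx}N\Big)\Big|\ll B+\ell^{-1/3}N\eta\ll\ell^{-1/3}N\eta.$$
Thus $\mathbb E|Y_{j,A}|\ll\ell^{-1/3}/T$.

**Case 3: $2\le|A|<n$.** The $q_i$ are independent, so Lemma 6.2 and (6.1) give
$$\mathbb EY_{j,A}^2\ll\prod_{i\notin A}\eta_i^2\prod_{i\in A}\eta_i\sum_{g,g'}h^{-1}\ll\frac{\ell^3}{TB}.$$
Again $\mathbb E|Y_{j,A}|\ll\ell^{-1/3}/T$.

**Case 4: $|A|=n$.** Let $\mu_i$ be the minimum in Lemma 6.2 for $\eta_i=2^{-j_i}$ and $\eta_i'=2^{-j_i'}$. Then
$$\mathbb E\Big(\sum_{j\in J}Y_{j,A}\Big)^2\ll\frac1{NT}\sum_{g,g'\in G'}\ \sum_{j,j'\in J}\ \prod_{i=1}^n\frac{(\eta_i\eta_i')^{1/2}}{\mu_i}.\tag{6.2}$$
The product is at most $h^{-n/2}\le h^{-3/2}$. By (6.1), the pairs with $h>B$ contribute $O(|J|^2B^{-1/3}/T)$, which is $O(|J|/T)$.

Suppose that $h\le B$, and let $(a_0,b_0)$ attain $h$. Every vector of $\Lambda_{g,g'}$ parallel to $(a_0,b_0)$ is an integer multiple of it. Every other vector $(a,b)$ satisfies $|ab_0-a_0b|\ge N/B$. If also $ab\ne0$, this gives $|ab|\ge N/(2B^2)\ge N^{2/3}$. With $r=\log_2|a_0/b_0|$, it follows that
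$$\frac{(\eta_i\eta_i')^{1/2}}{\mu_i}\le h^{-1/2}\,2^{-|j_i-j_i'-r|/2}+N^{-1/3}.$$
The sum of the right side over the $O(\ell)$ values of $j_i'$ is $O(h^{-1/2})$. So these pairs contribute to (6.2) at most a constant times
$$\frac{|J|}{NT}\sum_{g,g'}h^{-3/2}\ll\frac{|J|}T.$$

Adding the four cases proves the lemma. ∎

## 7. Proofs of Propositions 4.4 and 4.5

### 7.1. Proof of Proposition 4.4

By Lemma 6.1, $\mathbb P^*(w_{\max}>\ell^{n-1}\log\ell)\ll1/\log\ell$. This proves the first assertion.

All boxes of weight at most $1$ lie in $\{y\in[0,N]^n:\prod_iy_i\le N\}$, a set of measure $O(N\ell^{n-1})$. Hence
$$V(L)\ll\ell^{n-1}+\sum_{w(g)>1}w(g).$$
Let $Z_T$ be the number of $g\in\mathbb Z/N$ with $v(g)$ in a cell of level $T$, and put $T_0=\ell^{n-1}(\log\ell)^{-2n}$. When the first assertion holds, the last sum is at most $S_1+S_2$, where
$$S_1=\sum_{1\le T\le T_0}TZ_T,\qquad S_2=\sum_{2^{-n}T_0<w(g)\le\ell^{n-1}\log\ell}w(g).$$

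The sum $S_2$ covers $O(\log\log\ell)$ dyadic ranges of weights. Lemma 6.1 therefore gives $\mathbb E^*S_2\ll\ell^{n-1}\log\log\ell$.

For $S_1$, let $J_T$ be the set of regular cells of level $T$. By (5.2) and (5.3), the cells that are not regular and the elements outside $G'$ contribute $O(\ell^{n-4/3}/T)$ to $\mathbb EZ_T$. Lemma 6.3 now gives
$$\mathbb E\Big|S_1-2^n\sum_{1\le T\le T_0}|J_T|\Big|\ll\ell^{n-4/3}\log\ell+(\ell^{n-1}T_0)^{1/2}\ll\frac{\ell^{n-1}}{(\log\ell)^n}.$$
By (5.1), the corresponding expectation under $\mathbb P^*$ is $O(\ell^{n-1})$. Moreover, $\sum_{1\le T\le T_0}|J_T|\ll\ell^{n-1}\log\ell$.

Markov's inequality now shows that $S_1+S_2\ll\ell^{n-1}\log\ell$ with $\mathbb P^*$-probability $1-o(1)$. ∎

### 7.2. Proof of Proposition 4.5

Put $\theta=2/(2n-1)$. Then $1/n<\theta<1/(n-1)$ and $\theta\le2/5$. Call a cell *central* if
$$\eta_i\ge N^{-\theta}\ \text{ for all }i\qquad\text{and}\qquad\ell^{n-11/10}\le T\le\ell^{n-21/20}.$$
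A central cell has $\eta_i\le N^{-1+(n-1)\theta}=N^{-1/(2n-1)}$, so it is regular. The range contains $\asymp\log\ell$ levels. Since $n\theta>1$, each of them has $\asymp\ell^{n-1}$ central cells. Let $Q$ be the set of $g\in G'$ with $v(g)$ in a central cell.

**Step 1: The weight of $Q$.** Apply Lemma 6.3 and Markov's inequality to the central cells of each level. With $\mathbb P$-probability $1-O(\ell^{-1/50})$, every level $T$ in the range contains $\asymp\ell^{n-1}/T$ elements of $Q$. In that case
$$|Q|\ll\ell^{1/10},\qquad\sum_{g\in Q}w(g)\gg\ell^{n-1}\log\ell.\tag{7.1}$$

**Step 2: Close pairs.** Let $C_j$ and $C_{j'}$ be central cells of levels $T$ and $T'$. Consider the pairs $g,g'\in G'$ with $h>B$, $v(g)\in C_j$ and $v(g')\in C_{j'}$. By Lemma 6.2, their expected number is at most a constant times
$$\frac1{N^2TT'}\sum_{A\subset\{1,\dots,n\}}\ \sum_{\substack{g,g'\in G'\\h>B}}\ \prod_{i\in A}(h\eta_i\eta_i')^{-1/2}.$$
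By (6.1), the inner sum is bounded by a constant times

- $N^2$, if $A=\emptyset$;
- $N^{\theta+3/2}\ell^2$, if $|A|=1$;
- $N^{(n-1)\theta+1}\ell^3$, if $2\le|A|<n$;
- $N^2(TT')^{1/2}B^{-1/3}$, if $|A|=n$.

Each of these is $O(N^2)$. The expected number of pairs is therefore $O(1/(TT'))$.

For given levels, there are $O(\ell^{2n-5/2})$ pairs of cells with $|j_i-j_i'|\le\sqrt\ell$ for some $i$. The sum of $1/(TT')$ over the levels in the range is $O(\ell^{11/5-2n})$. Thus, with $\mathbb P$-probability $1-O(\ell^{-3/10})$,
$$\text{the cells of any }g,g'\in Q\text{ with }h(g,g')>B\text{ satisfy }|j_i-j_i'|>\sqrt\ell\text{ for all }i.\tag{7.2}$$

**Step 3: One vector from each line.** By (5.1), both (7.1) and (7.2) hold with $\mathbb P^*$-probability $1-o(1)$. By Proposition 4.4, so does $w_{\max}\le\ell^n$. Assume all three.

Suppose that $g,g'\in Q$ and $h(g,g')\le B$. Then $av(g)+bv(g')\in\mathbb Z^n$ for some nonzero integers with $|a|,|b|\le B$. The coordinates of this vector have absolute value at most $4BN^{-1/(2n-1)}<1$. So it vanishes, and $v(g)$ and $v(g')$ are collinear.

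For each line spanned by some $v(g)$ with $g\in Q$, choose a primitive vector of $\Lambda=\mathbb Z^n+\mathbb Z\,q/N$ on that line. It equals $v(u)$ for a small element $u$. Let $U$ be the set of these elements, so that $|U|\le|Q|$.

The elements $g\in Q$ on the line of $u$ satisfy $v(g)=kv(u)$ and $w(g)=|k|^{-n}w(u)$, for distinct nonzero integers $k$. Therefore
$$\sum_{u\in U}w(u)\ge\frac1{2\zeta(n)}\sum_{g\in Q}w(g)\gg\ell^{n-1}\log\ell.$$
Since $1\le w(g)\le w(u)\le\ell^n$, we also have $|k|\le\ell$.

Elements of $Q$ on different lines have $h>B$, so (7.2) applies to them. Hence, for distinct $u,u'\in U$ and every $i$, the numbers $|v_i(u)|$ and $|v_i(u')|$ differ by a factor of at least $2^{\sqrt\ell-1}/\ell\ge2^{\sqrt\ell/2}$. This is the required separation. ∎

## References

[ABH] C. Aistleitner, B. Borda and M. Hauke, *On the distribution of partial quotients of reduced fractions with fixed denominator*, Trans. Amer. Math. Soc. 377 (2024).

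[APS] M. F. Atiyah, V. K. Patodi and I. M. Singer, *Spectral asymmetry and Riemannian geometry II*, Math. Proc. Cambridge Philos. Soc. 78 (1975), 405–432.

[Bo] B. H. Bowditch, *Bilipschitz triangulations of riemannian manifolds*, preprint, University of Warwick.

[By] V. A. Bykovskii, *The discrepancy of the Korobov lattice points*, Izv. Math. 76 (2012), 446–465.

[Cha] J. C. Cha, *A topological approach to Cheeger–Gromov universal bounds for von Neumann ρ-invariants*, Comm. Pure Appl. Math. 69 (2016); arXiv:1405.1805.

[CL] J. C. Cha and G. Lim, *Quantitative bordism over acyclic groups and Cheeger–Gromov ρ-invariants*, arXiv:2404.11885.

[CMS] J. Cheeger, W. Müller and R. Schrader, *On the curvature of piecewise flat spaces*, Comm. Math. Phys. 92 (1984), 405–454.

[Da] M. W. Davis, *Groups generated by reflections and aspherical manifolds not covered by Euclidean space*, Ann. of Math. 117 (1983), 293–324.

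[Ha] G. Halász, *On Roth's method in the theory of irregularities of point distributions*, in: Recent Progress in Analytic Number Theory, Vol. 2, Academic Press, 1981, 79–94.

[Il] A. A. Illarionov, *Distribution of Korobov–Hlawka sequences*, Sb. Math. 213 (2022), 1222–1249.

[JR] W. Jaco and J. H. Rubinstein, *Layered-triangulations of 3-manifolds*, preprint, 2006.

[JRT] W. Jaco, J. H. Rubinstein and S. Tillmann, *Minimal triangulations for an infinite family of lens spaces*, J. Topol. 2 (2009); arXiv:0805.2425.

[LP] M. Lackenby and J. S. Purcell, *The triangulation complexity of elliptic and sol 3-manifolds*, Math. Ann. 390 (2024).

[LW] G. Lim and S. Weinberger, *Bounds on Cheeger–Gromov invariants and simplicial complexity of triangulated manifolds*, J. Reine Angew. Math. 808 (2024); arXiv:2301.08870.

[Mat] S. V. Matveev, *Complexity theory of three-dimensional manifolds*, Acta Appl. Math. 19 (1990), 101–130.

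[Ro] K. F. Roth, *On irregularities of distribution*, Mathematika 1 (1954), 73–79.

[Wa] C. T. C. Wall, *Surgery on Compact Manifolds*, 2nd ed., Amer. Math. Soc., 1999.
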